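# Temperature determines the flow: Charney's conjecture for two-dimensional Rayleigh–Bénard convection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that temperature observations alone determine the state of two-dimensional Rayleigh–Bénard convection between rigid plates, at every Rayleigh and Prandtl number. The state is determined exactly on the global attractor and asymptotically off it. A generic network of $O(\mathrm{Ra}^{3/4})$ thermometers, read at discrete times, suffices. Cycled 4D-Var based on these readings recovers velocity and temperature exponentially fast, with an error uniformly bounded in terms of the noise. We also prove a temperature-only result for the rotating Oberbeck–Boussinesq system of Feireisl, Gwiazda and Świerczewska-Gwiazda.

## 1. Introduction

Let $\Omega=\mathbb T\times(0,1)$, where $\mathbb T=\mathbb R/L\mathbb Z$. Let $\mathrm{Ra}>0$ be the Rayleigh number and $\nu=\Pr>0$ the Prandtl number. The Rayleigh–Bénard system for $z=(u,\theta)$ is

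$$
\begin{gathered}
u_t+u\cdot\nabla u+\nabla p=\nu\Delta u+\nu\,\mathrm{Ra}\,\theta e_2,\qquad \operatorname{div}u=0,\qquad \theta_t+u\cdot\nabla\theta=\Delta\theta,\\
u|_{y=0,1}=0,\qquad \theta|_{y=0}=1,\qquad\theta|_{y=1}=0 .
\end{gathered}\tag{1}
$$

All fields, including $p$, are periodic in $x$. The system generates a semigroup $\mathcal M_t$ on $H=L^2_\sigma\times L^2$ with a compact global attractor $\mathcal A$ [13, 21]. We write $\|\cdot\|$ for $L^2$ norms and $B_R$ for the closed ball of radius $R$ in $H$.

Charney's conjecture [5] is that the temperature history of a flow determines its other state variables.

### Previous results

The convergence theorems for data assimilation in (1) at general parameters use velocity observations. Building on the nudging scheme of Azouani, Olson and Titi [4], Farhat, Jolly and Titi [8] showed that coarse velocity data suffice. With stress-free plates one velocity component suffices [11]. Feireisl, Gwiazda and Świerczewska-Gwiazda [12] proved convergence of velocity nudging for a rotating Oberbeck–Boussinesq system.

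Temperature-only theorems were known when nonlinear inertia is absent or weak:

- convection in porous media (Farhat, Lunasin and Titi [9]);
- the planetary geostrophic model (the same authors [10]);
- Rayleigh–Bénard convection with $\Pr$ infinite or large compared with $\mathrm{Ra}$ (Farhat, Glatt-Holtz, Martinez, McQuarrie and Whitehead [7]).

For (1) in general, temperature nudging can fail [1, 2]. Farhat, Lunasin and Titi raised the question whether any temperature-only algorithm exists. They wrote that they "believe that knowing the temperature trajectory does not, in general, determine the velocity vector field in the 2D Bénard convection model" [9]. Recent ensemble Kalman filter experiments on a doubly periodic variant support the conjecture [14].

### New results

A *parallel flow* is a solution of the form $u=(v(y,t),0)$, $\theta=\theta(y,t)$. Here $v$ and $\theta$ solve decoupled heat equations, so $\theta$ does not determine the decaying transient $v$.

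**Theorem 1 (uniqueness).** *Let $z_1,z_2$ solve (1), and suppose their temperatures agree on a nonempty open subset of space-time.*

*(a) If both solutions lie on $\mathcal A$, then $z_1=z_2$.*

*(b) If $\Pr\ge1/2$, then for arbitrary initial data either $z_1=z_2$ or both are parallel flows.*

Fix a sampling period $\tau>0$. A *network* is an $N$-tuple of points $(\xi_i,\tau_i)\in\Omega\times(0,\tau)$. The thermometer at $\xi_i$ is read at the times $\tau_i+l\tau$, $l\in\mathbb Z$. Let $\mathcal O_n(z)\in\mathbb R^{nN}$ list the readings during $(0,n\tau)$ of the solution with initial value $z$.

**Theorem 2 (finitely many thermometers).** *There is $c=c(L)$ such that, for all $\mathrm{Ra},\Pr,\tau>0$ and*
$$N\ge c\,(\Pr+\Pr{}^{-1})(1+\mathrm{Ra})^{3/4},$$
*Lebesgue-almost every network has the following properties.*

*(a) The map $\mathcal O_1:\mathcal A\to\mathbb R^N$ is injective.*

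*(b) Given $R>0$ and $\gamma\in(0,1)$, for every sufficiently large $n$ there is $C$ such that*
$$
\|\mathcal M_{n\tau}z_1-\mathcal M_{n\tau}z_2\|\le\gamma\|z_1-z_2\|+C\,|\mathcal O_n(z_1)-\mathcal O_n(z_2)|\qquad(z_1,z_2\in B_R).\tag{2}
$$

Iterating (2) shows that any two solutions converge to each other if the differences of their readings tend to zero. If the readings agree, the convergence is exponential.

The algorithm is cycled 4D-Var [17]. Let $H_m\subset H$ be spanned by the first $m$ eigenfunctions of $A$, the direct sum of the Stokes operator and the Dirichlet Laplacian. Let $z(t)$ be the true solution. Choose $R$ so that $z(t)\in B_R$ for $t\ge0$ and $\mathcal A\subset B_{R/2}$.

With $T=n\tau$, the data in the $k$-th window are $d_k=\mathcal O_n(z(kT))+e_k$, where the errors $e_k$ are arbitrary. Start from any $b_0\in B_R$ and set
$$
v_k\in\operatorname*{arg\,min}_{v\in H_m\cap B_{2R}}\Big(\|v\|^2+\Lambda^2|\mathcal O_n(b_k+v)-d_k|^2\Big),\qquad b_{k+1}=\mathcal M_T(b_k+v_k).
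$$

**Theorem 3 (data assimilation).** *Take a network as in Theorem 2. If $n$, then $\Lambda$, then $m$ are chosen large enough, depending on the true solution only through $R$, then for all $k\ge1$*
$$\|b_k-z(kT)\|\le2^{-k}\|b_0-z(0)\|+\Lambda\max_{l<k}|e_l|.$$

Theorem 4, in Section 6, gives an estimate like (2) for the rotating system of [12].

**Idea of the proof.** A velocity perturbation that leaves the temperature unchanged is tangent to the isotherms. When this is inserted into the vorticity equation at a rigid plate, the second derivatives of the wall heat flux cancel. The heat flux then satisfies a first-order Hamilton–Jacobi equation. Since it is smooth and periodic, its characteristics cannot cross, and this leaves no room for persistent perturbations.

**Scope.** The bound on $N$ is explicit, but $n$, $C$, $\Lambda$ and $m$ come from compactness. Theorem 3 uses a global minimizer of a finite-dimensional problem that may be nonconvex. For $\Pr<1/2$ we do not classify transient pairs with equal temperature; Theorem 2 shows that they merge exponentially. We do not treat three-dimensional Rayleigh–Bénard convection or stress-free plates.

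## 2. Preliminaries

Let $z_1,z_2$ solve (1), with mean $\bar z=(U,\Theta)$. The linearization about $\bar z$, for $\delta=(w,\vartheta)$, is
$$
\begin{gathered}
w_t+U\cdot\nabla w+w\cdot\nabla U+\nabla\pi=\nu\Delta w+\nu\,\mathrm{Ra}\,\vartheta e_2,\qquad\operatorname{div}w=0,\\
\vartheta_t+U\cdot\nabla\vartheta+w\cdot\nabla\Theta=\Delta\vartheta,\qquad \delta|_{y=0,1}=0.
\end{gathered}\tag{3}
$$
We write this as $\delta'=\mathcal L(\bar z)\delta$. Since the nonlinearity is quadratic, $z_1-z_2$ solves (3) exactly.

A **triple** $(z_1,z_2,\delta)$ consists of two solutions of (1) and a solution of (3) with $z_1-z_2=\lambda\delta$ for a constant $\lambda\ge0$. It is **invisible** if $\vartheta\equiv0$. It is **ancient** if it is defined for all $t\le0$, both $z_i$ lie on $\mathcal A$, and $\sup_{t\le0}\|\delta(t)\|<\infty$.

Triples remain triples under time shifts and under multiplication of $\delta$ by a positive constant. A smooth limit of triples with nonzero limiting $\delta$ is a triple, because the constants $\lambda$ stay bounded.

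We use the following standard facts. They follow from the energy estimates and maximum principle in [13] and [21, Ch. III], together with parabolic smoothing.

**(R1)** On $\mathcal A$ we have $0\le\theta\le1$. Solutions starting in a bounded subset of $H$ are bounded in $L^\infty(0,\infty;H)$, in $L^2(0,T;H^1)$, and in $C^m(\overline\Omega\times[t_0,\infty))$ for all $m$ and $t_0>0$. They approach $\mathcal A$ uniformly, in every $C^m(\overline\Omega)$.

**(R2)** For such $z_1,z_2$, solutions of (3) satisfy $\|\delta(t)\|\le Ce^{Ct}\|\delta(0)\|$ and
$$\|\delta\|_{L^2(0,T;H^1)}+\|\delta\|_{C^m(\overline\Omega\times[t_0,T])}\le C_{m,t_0,T}\|\delta(0)\|.$$
In these norms $\delta$ is a locally Lipschitz function of $(z_1(0),z_2(0),\delta(0))$.

**Lemma 5.** *Solutions of (1) and (3) are real analytic in $(x,y,t)$, up to the plates, for $t>0$.*

*Proof.* We use the parameter trick (see [3]). Shift time so that the initial data are smooth, and subtract $1-y$ from both temperatures. Then $X=(z_1,z_2,\delta)$ solves $X'+\mathbf AX=\mathbf B(X)$. Here $\mathbf A$ is a direct sum of Stokes and Dirichlet operators, and $\mathbf B$ is a first-order operator, polynomial of degree two.

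The function $X_{r,c}(x,y,t)=X(x+ct,y,rt)$ has the same initial value and solves
$$Y'+r\mathbf AY=r\mathbf B(Y)+c\,\partial_xY .$$
This equation is a continuous polynomial in $(Y,r,c)$ on the complexified space $H^1(0,T;L^2)\cap L^2(0,T;D(\mathbf A))$. Its linearization in $Y$ at $(X,1,0)$ is a uniquely solvable linear parabolic problem. By the implicit function theorem, $(r,c)\mapsto X_{r,c}(T)\in H^1$ extends holomorphically near $(1,0)$.

The identity $X=\mathbf A^{-1}(\mathbf B(X)-X_t)$ and elliptic regularity upgrade this to holomorphy with values in every $H^m$. So $X$ is locally holomorphic in $(x,t)$ and smooth in $y\in[0,1]$.

Now solve the vorticity equations for $\partial_y^4$ of the stream functions, and the heat equations for $\partial_y^2$ of the temperatures. This gives a polynomial system in Cauchy–Kovalevskaya form with respect to $y$. The Cauchy data on any level $y=y_0\in[0,1]$ generate a local analytic solution. Uniqueness in the abstract Cauchy–Kovalevskaya theorem [18] holds among functions smooth in $y$ and holomorphic in $(x,t)$. Hence this analytic solution is ours. ∎

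## 3. Invisible perturbations

The main result of this section is a Liouville theorem.

**Proposition 6.** *Every ancient invisible triple has $\delta=0$.*

For an invisible triple, $\theta_1=\theta_2=\Theta$. Put $s=1-\Theta$, and let
$$\alpha(x,t)=s_y(x,0,t)$$
be the heat flux at the lower plate. By Hopf's lemma and compactness in $C^1$, this flux has a positive lower bound on $\mathcal A$.

**Standing assumptions for §§3.1–3.3.** The triple is invisible on an open half-line $I$, and $w\not\equiv0$. The triple and all its derivatives are bounded on $I$, and $\inf\alpha>0$.

Write $U=(\Psi_y,-\Psi_x)$ and $w=(\psi_y,-\psi_x)$, with $\Psi,\psi=O(y^2)$. Put $\{a,b\}=a_yb_x-a_xb_y$. Equation (3) and the mean of the two copies of (1) give
$$s_t+\{\Psi,s\}=\Delta s,\qquad\{\psi,s\}=0,\tag{4}$$
$$(\partial_t-\nu\Delta)\Delta\psi+\{\Psi,\Delta\psi\}+\{\psi,\Delta\Psi\}=0,\tag{5}$$
$$(\partial_t-\nu\Delta)\Delta\Psi+\{\Psi,\Delta\Psi\}+\tfrac{\lambda^2}4\{\psi,\Delta\psi\}=\nu\,\mathrm{Ra}\,s_x.\tag{6}$$

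### 3.1 The Hamilton–Jacobi equation at the wall

Set $\varepsilon=1-2\nu$ and $Z=\alpha^{-2}$.

**Lemma 7.** *There are analytic functions $f(t)$ and $g(t)$, with $f$ bounded and $f\not\equiv0$, such that $\psi=f\alpha^2y^2+O(y^4)$ and*
$$
f'Z-\varepsilon fZ_t-\nu f\,\frac{Z_x^2}{Z}=12\nu g.\tag{7}
$$

*Proof.* The first equation in (4) and its $y$-derivative at $y=0$ give
$$s=\alpha y+\tfrac16(\alpha_t-\alpha_{xx})y^3+O(y^4).\tag{8}$$
Near the plate, $(x,s)$ are coordinates, and $\{\psi,s\}=0$ says that $\psi$ depends only on $s$ and $t$. Hence
$$\psi=f(t)s^2+h(t)s^3+g(t)s^4+O(s^5).$$
On the plate, (3) gives $\pi_x=\nu\psi_{yyy}=6\nu h\alpha^3$. Since $\pi$ is periodic, $h=0$. Therefore
$$\psi=f\alpha^2y^2+\big(\tfrac13f\alpha(\alpha_t-\alpha_{xx})+g\alpha^4\big)y^4+O(y^5).$$

At $y=0$, equation (5) reads $\psi_{yyt}=\nu(2\psi_{xxyy}+\psi_{yyyy})$. That is,
$$2(f\alpha^2)_t=\nu\big[8f(\alpha_x^2+\alpha\alpha_{xx})+8f\alpha(\alpha_t-\alpha_{xx})+24g\alpha^4\big].$$
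The terms with $\alpha_{xx}$ cancel. Dividing by $2\alpha^4$ gives (7).

If $f\equiv0$, then $\psi=O(y^4)$. By induction, (5) shows that all $y$-derivatives of $\psi$ vanish on the plate. Lemma 5 then gives $w\equiv0$, a contradiction. ∎

### 3.2 Uniform heat flux

Put $S=s_x$, $P=\psi_x$, $\Phi=\Psi_x$ and $V=\Psi_{xx}$. From (4) and the $x$-derivatives of (4) and (5),
$$s_yV=S_t-\Delta S+\{\Psi,S\}+\Phi_yS,\qquad s_yP=\psi_yS,\tag{9}$$
$$(\partial_t-\nu\Delta)\Delta P+\psi_y\Delta V-V\Delta\psi_y=-\{\Psi,\Delta P\}-\{P,\Delta\Psi\}-\Phi_y\Delta P+P\Delta\Phi_y.\tag{10}$$

**Lemma 8.** *If $\alpha_x\equiv0$, then $s$, $\Psi$ and $\psi$ are independent of $x$.*

*Proof.* Suppose $S\not\equiv0$. By analyticity and (8), $S=\sigma(x,t)y^m+O(y^{m+1})$ with $\sigma\not\equiv0$ and $m\ge4$. By (9),
$$V=-m(m-1)\alpha^{-1}\sigma y^{m-2}+O(y^{m-1}),\qquad P=2f\alpha\sigma y^{m+1}+O(y^{m+2}).$$
The right side of (10) is $O(y^m)$. The coefficient of $y^{m-3}$ on the left is
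$$-2f\alpha\sigma\; m(m-1)(m-2)\,[\nu(m+1)+m-3].\tag{11}$$
This is not identically zero, a contradiction. So $S\equiv0$, and (9) and analyticity give $P=V=0$. Finally $\Phi=0$, because $\Phi_x=V$ and $\Phi$ has zero mean in $x$. ∎

### 3.3 Nonuniform heat flux

**Lemma 9.** *If $\alpha_x\not\equiv0$, then $\nu<1/2$ and $\int_I\sup_x|\alpha_x|\,dt<\infty$.*

*Proof.* Suppose first that $\varepsilon=0$. Choose a time at which $f\ne0$ and $Z$ is nonconstant. Evaluating (7) at a maximum and a minimum of $Z$ gives $f'=g=0$ at that time. Then $Z_x=0$, a contradiction. So $\varepsilon\ne0$.

Consider the characteristics
$$\xi'=\frac{2\nu}{\varepsilon}\,\frac{Z_x}{Z}(\xi,t).$$
They are analytic, exist on all of $I$, and do not cross. Differentiating (7) in $x$ shows that $\rho(t)=Z_x(\xi(t),t)$ satisfies
$$\varepsilon f\rho'=f'\rho+\nu f\rho^3/Z^2.$$

Fix $t_1$ with $f(t_1)\ne0$. If $\rho(t_1)=0$, then $\rho\equiv0$ by ODE uniqueness and analyticity. Otherwise
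$$\frac{\rho'}{\rho}-\frac{f'}{\varepsilon f}=\frac{\nu\rho^2}{\varepsilon Z^2}$$
has no poles. So at each time the vanishing orders $j$ of $f$ and $k$ of $\rho$ satisfy
$$j=\varepsilon k.\tag{12}$$
Some characteristic has $\rho\not\equiv0$, so $f$ has no zeros if $\varepsilon<0$. By (12), $\log|\rho|-\varepsilon^{-1}\log|f|$ is analytic across any zeros. Consequently, on every characteristic,
$$|\rho(t)|=|\rho(t_1)|\,\Big|\frac{f(t)}{f(t_1)}\Big|^{1/\varepsilon}\exp\Big(\frac\nu\varepsilon\int_{t_1}^t\frac{\rho^2}{Z^2}\Big).\tag{13}$$

Lemma 10 below deduces from (12) and (13) that $k$ is always even. So $\rho$ never changes sign, and every characteristic is monotone.

The characteristic through a critical point of $Z(\cdot,t_1)$ is stationary. Together with its translates by multiples of $L$, it confines every other characteristic to an interval of length $L$. Thus
$$\int_I\frac{|\rho|}{Z}\,dt\le\frac{|\varepsilon|L}{2\nu}.$$
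Since $\rho/Z$ is bounded, the exponent in (13) is bounded uniformly in time and over all characteristics. Hence $\sup_x|Z_x|\le C|f|^{1/\varepsilon}$. Using one characteristic with $\rho\not\equiv0$, we also get $\int_I|f|^{1/\varepsilon}dt<\infty$.

This proves the integral bound. It also excludes $\varepsilon<0$, since $f$ is bounded and $I$ has infinite length. ∎

Zeros of $f$ can occur only when $\nu<1/2$, so the next two lemmas are needed only in that case.

**Lemma 10.** *At a zero of $f$, the integer $k$ in (12) is even.*

*Proof.* Put the zero at $t=0$ and suppose that $k$ is odd. Then $1\le j<k$ and $k\ge3$. By (13), $\sup_x|\alpha_x|$ is comparable to $|t|^k$ near $0$. In particular $\alpha(x,0)=\alpha_0$ is constant.

Expand all functions at $(y,t)=(0,0)$, with coefficients depending on $x$. Give $y^at^b$ the *weight* $a+2b$, and call the least weight that occurs the *order*.

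*The leading part of $\psi$.* If $\psi$ has order $r$, the brackets in (5) have order at least $r-1$. The terms of weight $r-4$ show that the leading part $\psi_0$ satisfies $(\partial_t-\nu\partial_y^2)\partial_y^2\psi_0=0$.

A polynomial solution of the heat equation is determined by its Cauchy data at $y=0$. Here those data come from $\psi_{yy}=2f\alpha^2$ and $\psi_{yyy}=0$. So $r=2j+2$, and $\psi_0$ is even in $y$ and independent of $x$. Thus $W=\partial_y\psi_0$ is odd in $y$ and homogeneous of weight $p=2j+1$, with
$$W_t=\nu W_{yy},\qquad W_y(0,t)=ct^j,\quad c\ne0.$$

*The leading part of $S$.* Let $S_0$ be this part, of weight $n$. Since $S=\alpha_xy+O(y^3)$, we have $n\le2k+1$. Put $V_0=\partial_tS_0-\partial_y^2S_0$.

By (9), $V$ has order at least $n-2$, and its part of weight $n-2$ is $V_0/\alpha_0$. In particular $V_0=O(y^2)$. The function $\Phi$ also has order at least $n-2$, since it has zero mean in $x$. The leading part of $P$ is $WS_0/\alpha_0$.

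The right side of (10) has order at least $n+p-1$. The terms of weight $n+p-4$ give
$$(\partial_t-\nu\partial_y^2)(WS_0)_{yy}+W\partial_y^2V_0-V_0W_{yy}=0.\tag{14}$$
In the $x$-derivative of (6), all terms except $(\partial_t-\nu\partial_y^2)\Phi_{yy}$ have order at least $n-4$. Take the terms of weight $n-6$ and differentiate once more in $x$. This gives
$$(\partial_t-\nu\partial_y^2)\partial_y^2V_0=0.\tag{15}$$

Fix an $x$ at which $S_0\ne0$, and let $y^m$ be the lowest power of $y$ in $S_0$. If $m\ge2$, then $V_0=O(y^2)$ forces $m\ge4$. As in (11), the coefficient of $y^{m-3}$ in (14) is then nonzero. So $m=1$.

The coefficient of $y$ in $S_0$ is part of the expansion of $\alpha_x$. Therefore $n=2k+1$, and $S_0$ is odd in $y$.

Integrate (14) once in $y$:
$$(\partial_t-\nu\partial_y^2)(WS_0)_y+W\partial_yV_0-V_0W_y=0.$$
There is no constant of integration because the left side is odd in $y$. Put $G=\partial_yS_0$ and use $W_t=\nu W_{yy}$. The equation becomes
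$$2(WG_t-W_tG)=(1+\nu)WG_{yy}-(1-3\nu)W_yG_y.\tag{16}$$
By (15), $(\partial_t-\nu\partial_y^2)(G_t-G_{yy})$ is independent of $y$. Its weight $2k-4$ is positive, so
$$G_{tt}-(1+\nu)G_{tyy}+\nu G_{yyyy}=0\quad\text{at }t=0.\tag{17}$$
This contradicts the next lemma. ∎

**Lemma 11.** *Let $1\le j<k$ be integers with $k$ odd, and let $\nu=(k-j)/(2k)$. No nonzero homogeneous polynomials $W,G$ of weights $p=2j+1$ and $q=2k$ satisfy $W_t=\nu W_{yy}$, (16) and (17).*

*Proof.* The heat equation gives $W(y,0)\not\equiv0$. Also $G(y,0)\not\equiv0$: if $t^i$ with $i\ge1$ were the lowest power of $t$ in $G$, the coefficient of $t^{i-1}$ in (16) would be nonzero. Normalize
$$W=y^p+a\,ty^{p-2}+\cdots,\qquad G=y^q+b\,ty^{q-2}+\tfrac12d\,t^2y^{q-4}+\cdots,$$
where $a=\nu p(p-1)$. Put $Q=q(q-1)$.

Divide (16) by $WG$. Evaluate the result and its $t$-derivative at $(y,t)=(1,0)$, and evaluate (17) there too:
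$$
\begin{aligned}
2(b-a)&=(1+\nu)Q-(1-3\nu)pq,\\
d-b^2&=-\nu a(4p-6)-(1+\nu)(2q-3)b+(1-3\nu)(aq+bp),\\
d&=\big(Q-2(2q-3)\big)\big((1+\nu)b-\nu Q\big).
\end{aligned}
$$
Set $X=Q-b$ and $Y=b-\nu Q$. Eliminating $d$ gives
$$XY=(2q-3)(Y-\nu X)-\nu a(4p-6)+(1-3\nu)(aq+bp).\tag{18}$$

Since $k$ is odd, either $q=6$ or $q\ge10$. For $q=6$ there are two cases, and (18) fails in both:

| $\nu$ | $p$ | $a$ | $b$ | $X$ | $Y$ | left side | right side |
|---|---|---|---|---|---|---|---|
| $1/3$ | $3$ | $2$ | $22$ | $8$ | $12$ | $96$ | $80$ |
| $1/6$ | $5$ | $10/3$ | $40/3$ | $50/3$ | $25/3$ | $1250/9$ | $770/9$ |

Let $q\ge10$. We have $p=1+(1-2\nu)q$, $\nu q\ge1$ and $1-3\nu+4\nu^2\ge7/16$. The formula for $b$ therefore yields
$$
\begin{aligned}
X&=(1-\nu)q\,\big[(1-3\nu+4\nu^2)q-2\nu\big]>0,\\
Y&=(1-\nu)q\,\big[\nu q(3-4\nu)-(1-2\nu)\big]\ge2(1-\nu)^2\nu q^2.
\end{aligned}
$$

If $\nu\ge1/3$, then (18) gives $X\le2q-3$. But $(1-\nu)q=k+j\ge q/2+1$, so
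$$X\ge(q/2+1)(7q/16-1)>2q-3.$$

If $\nu<1/3$, put $e=1-3\nu>0$. Then $aq+bp\le q(2\nu q^2+Y)\le\frac{13}4qY$, so (18) gives $X/q\le2+\frac{13}4e$. But $q\ge10$ gives
$$\frac Xq\ge\frac{(2+e)(34+16e+40e^2)}{27}\ge\frac{68+66e+96e^2}{27}>2+\frac{13}4e .$$
Both cases are impossible. ∎

### 3.4 Proofs of Proposition 6 and Theorem 1

*Proof of Proposition 6.* Suppose $w\not\equiv0$. By (R1) and (R2), the standing assumptions hold on $(-\infty,0)$. By Lemma 9,
$$\int_{-\infty}^0\sup_x|\alpha_x|\,dt<\infty,$$
which is trivial if $\alpha_x\equiv0$.

By analyticity, $M_n=\sup_{t\le-n}\|w(t)\|$ is positive. Choose $t_n\le-n$ with $\|w(t_n)\|\ge M_n/2$. Shift $t_n$ to $0$ and divide $\delta$ by $M_n$. By (R1) and (R2), a subsequence converges smoothly on compact time intervals to an ancient invisible triple. The limit has $\|w(0)\|\ge1/2$ and $\alpha_x\equiv0$.

By Lemma 8, the limiting $U$ and $w$ are horizontal and independent of $x$. The horizontal average of (3) then gives $w_t=\nu w_{yy}$, with zero boundary values. A solution of this equation that is bounded on $(-\infty,0]$ vanishes. This is a contradiction. ∎

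*Proof of Theorem 1.* By Lemma 5, the triple $(z_1,z_2,z_1-z_2)$ is invisible. Part (a) follows from Proposition 6.

For (b), suppose $z_1\ne z_2$. By (R1), the standing assumptions hold on some half-line $(t_*,\infty)$. Since $\nu\ge1/2$, Lemma 9 gives $\alpha_x\equiv0$. By Lemma 8 both solutions are parallel for $t>t_*$, and by analyticity for all $t>0$. ∎

## 4. Finitely many thermometers

Using generic point values to distinguish elements of a finite-dimensional set is an idea of Friz and Robinson [15] and Kukavica and Robinson [16]. To obtain the stability estimate (2), we apply it to a set that also contains infinitesimal perturbations.

**Lemma 12.** *There is a compact set $K\subset H^3$ of Hausdorff dimension at most $c(L)(\nu+\nu^{-1})(1+\mathrm{Ra})^{3/4}$ with the following property. For every ancient triple and every $t\le0$, we have $(z_1(t),z_2(t),r\delta(t))\in K$ for some $r>0$.*

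*Proof.* In this proof, constants $c,c'$ depend only on $L$.

*Step 1: construction.* Put $\beta=(\nu\mathrm{Ra})^{2/3}$, and use the norm $|\delta|_\beta^2=\|w\|^2+\beta\|\vartheta\|^2$ on $H$. Couple two copies of (1) with
$$\eta'=\big(\mathcal L(\bar z)+1-|\eta|_\beta^2\big)\eta .$$
Let $K$ be the union of the bounded complete trajectories of this system.

For $z_i$ on $\mathcal A$ we have $\frac d{dt}|\eta|_\beta^2\le2(C_0-|\eta|_\beta^2)|\eta|_\beta^2$. So solutions are bounded forward in time, and $|\eta|_\beta^2\le C_0$ on $K$. The set $K$ is invariant, and it is compact by smoothing. For an ancient triple,
$$\eta(t)=e^t\delta(t)\Big(1+2\int_{-\infty}^te^{2t'}|\delta(t')|_\beta^2\,dt'\Big)^{-1/2}$$
is a bounded solution. This proves the stated property.

*Step 2: dissipation.* We need the classical bound [6], uniformly on $\mathcal A$:
$$E:=\frac1T\int_0^T\|\nabla u\|^2dt\le c(1+\mathrm{Ra})^{3/2}+O(1/T).\tag{19}$$
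Here is the short proof, following [20]. Let $J(y)$ be the time average of $\int_{\mathbb T}(\theta u\cdot e_2-\theta_y)\,dx$. Up to errors $O(1/T)$, the heat equation shows that $J$ is constant. The kinetic energy balance gives $E=\mathrm{Ra}(J-L)$ up to the same error.

Average $J$ over $0<y<\ell$, and use $0\le\theta\le1$ and Poincaré's inequality. This gives $J\le c(\ell^{1/2}E^{1/2}+\ell^{-1})+O(1/T)$. The choice $\ell=(1+\mathrm{Ra})^{-1/2}$ yields (19).

*Step 3: traces.* We use the Constantin–Foias–Temam theorem [21, Ch. V]. Suppose a flow is uniformly differentiable on a compact invariant set, and the long-time averages of the $D$-dimensional traces of its linearized generator are uniformly negative there. Then the set has Hausdorff dimension at most $D$. Differentiability holds here by the usual energy estimates.

Put $\nu_*=\min(1,\nu)$. Integration by parts and $|\Theta|\le1$ give
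$$\langle\mathcal L(\bar z)\delta,\delta\rangle_\beta\le-\tfrac{\nu_*}2|\nabla\delta|_\beta^2+\int|\nabla U||w|^2+\beta|\delta|_\beta^2.$$
The same holds with $z_i$ in place of $\bar z$.

The linearized generator $\mathbf L$ of the coupled system is block triangular. Its diagonal blocks are $\mathcal L(z_1)$, $\mathcal L(z_2)$, and $\mathcal L(\bar z)+1$ plus a nonpositive operator. Give $v\in H^3$ the norm
$$|v|^2=|v_1|_\beta^2+|v_2|_\beta^2+\kappa^2|v_3|_\beta^2.$$
Since $\eta$ is bounded in $C^1$ on $K$, the off-diagonal blocks contribute at most $C\kappa|\nabla v||v|$ to the quadratic form. For small $\kappa$, therefore,
$$\langle\mathbf Lv,v\rangle\le-\tfrac{\nu_*}4|\nabla v|^2+\int(|\nabla u_1|+|\nabla u_2|)\varrho_v+(\beta+2)|v|^2,$$
where $u_i$ is the velocity of $z_i$ and $\varrho_v$ is the pointwise density of $|v|^2$.

For an orthonormal family $v^1,\dots,v^D$, put $\varrho=\sum\varrho_{v^i}$. The Lieb–Thirring inequality [21, Appendix] gives $D^2/L\le\|\varrho\|^2\le c\sum|\nabla v^i|^2$. Hence
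$$\sum_i\langle\mathbf Lv^i,v^i\rangle\le-c'\nu_*D^2+\frac c{\nu_*}\big(\|\nabla u_1\|^2+\|\nabla u_2\|^2\big)+(\beta+2)D.$$
By (19), the long-time average is negative once $D\ge c\nu_*^{-1}\big(\beta+(1+\mathrm{Ra})^{3/4}\big)$. This gives the dimension bound. ∎

For $\zeta\in K$, solve (1) and (3) with initial data $\zeta$. Let $\vartheta_\zeta$ be the temperature component of $\delta$ on $\mathcal Q=\Omega\times(0,\tau)$.

**Lemma 13.** *If $N>\dim_HK$, almost every $(P_1,\dots,P_N)\in\mathcal Q^N$ has the following property: if $\zeta\in K$ and $\vartheta_\zeta(P_i)=0$ for all $i$, then $\vartheta_\zeta\equiv0$.*

*Proof.* Suppose $\vartheta_\zeta\not\equiv0$ vanishes at every $P_i$. By analyticity there are space-time multi-indices $a_i$ with
$$\partial^{a_i}\vartheta_\zeta(P_i)=0,\qquad\nabla_{x,y,t}\partial^{a_i}\vartheta_\zeta(P_i)\ne0.$$
For fixed $a=(a_i)$, let $\mathcal Z_a\subset K\times\mathcal Q^N$ be the set defined by these conditions.

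By (R2), $\zeta\mapsto\vartheta_\zeta$ is Lipschitz into $C^m$ on compact subsets of $\mathcal Q$. By the mean value theorem, locally on $\mathcal Z_a$ one coordinate of each $P_i$ is a Lipschitz function of $\zeta$ and the other two coordinates.

So the projection of $\mathcal Z_a$ to $\mathcal Q^N$ is a countable union of Lipschitz images of subsets of $K\times\mathbb R^{2N}$. Its Hausdorff dimension is at most $\dim_HK+2N<3N$, so it is a null set. There are only countably many $a$. ∎

*Proof of Theorem 2.* Take a network as in Lemma 13. Call a triple *silent* on an interval if $\vartheta$ vanishes at all readings in that interval. Lemmas 12 and 13, analyticity and Proposition 6 give:

$(*)$ An ancient triple that is silent on $(-\tau,0)$ has $\delta=0$.

Applying $(*)$ to the difference of two trajectories on $\mathcal A$, shifted by $\tau$, proves (a).

For (b), consider the silent triples on $[\tau,n\tau]$ with $z_i(\tau)\in\overline{\mathcal M_\tau B_R}$ and $\|\delta(\tau)\|\le1$. Let $\mu_n$ be the supremum of $\|\delta(n\tau)\|$ over them. We claim that $\mu_n\to0$.

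If not, there are such triples with $\|\delta_n(n\tau)\|\ge c_0>0$ along a sequence $n\to\infty$. Choose $i_n\in\{1,\dots,n\}$ maximizing $e^{i/\sqrt n}\|\delta_n(i\tau)\|$. The maximum is at least $c_0e^{\sqrt n}$, so (R2) forces $i_n\to\infty$.

Shift $i_n\tau$ to $0$ and normalize so that $\|\delta_n(0)\|=1$. Then
$$\|\delta_n(-i\tau)\|\le e^{i/\sqrt n}\qquad(0\le i<i_n).$$
By (R1) and (R2), a subsequence converges to a silent ancient triple with $\|\delta(0)\|=1$. This contradicts $(*)$ and proves the claim.

By (R2), there is $C_1$ with $\|\delta(\tau)\|\le C_1\|\delta(0)\|$ whenever $z_i(0)\in B_R$. Fix any $n$ with $C_1\mu_n<\gamma$. Suppose (2) fails for each $C=l\in\mathbb N$. Then there are normalized differences $\delta_l$ with $\|\delta_l(0)\|=1$ and
$$\|\delta_l(n\tau)\|>\gamma+l\,\big|\text{readings of }\vartheta_l\text{ in }(0,n\tau)\big|.$$
The left side is bounded. So a subsequence converges smoothly on $[\tau,n\tau]$ to a silent triple with $\|\delta(\tau)\|\le C_1$ and $\|\delta(n\tau)\|\ge\gamma$. This contradicts $C_1\mu_n<\gamma$. ∎

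## 5. Convergence of 4D-Var

Estimates of the form (2) are the usual detectability hypothesis in moving-horizon estimation [19]. We use the comparison argument of that theory.

*Proof of Theorem 3.* Choose $n$ so that $\mathcal M_TB_{3R}\subset B_R$ and (2) holds on $B_{3R}$ with $\gamma=1/12$. Let $\Lambda\ge8C$. Define
$$\omega_m=\sup\Big\{\frac{|\mathcal O_n(z_1)-\mathcal O_n(z_2)|}{\|z_1-z_2\|}:\ z_1\ne z_2\in B_{3R},\ z_1-z_2\perp H_m\Big\}.$$

We first show that $\omega_m\to0$. Take any sequence of such pairs with $m\to\infty$. The normalized differences satisfy $\delta_m(0)\rightharpoonup0$. By (R1), (R2) and the Aubin–Lions lemma, a subsequence converges to a finite-energy solution of a system (3) with zero initial value. This limit vanishes by the energy estimate. By (R2) the convergence is uniform at the reading times, so the readings tend to zero.

Choose $m$ with $\Lambda\omega_m\le1$. By induction $b_k\in B_R$, and a minimizer $v_k$ exists by compactness. Put $E_k=\|b_k-z(kT)\|$.

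Let $v^*$ be the orthogonal projection of $z(kT)-b_k$ onto $H_m$. It is admissible, and the square root of its cost is at most
$$E_k+\Lambda(\omega_mE_k+|e_k|)\le2E_k+\Lambda|e_k|.$$
The same bound holds for the minimizer. So $a_k=b_k+v_k$ satisfies
$$\|a_k-z(kT)\|\le3E_k+\Lambda|e_k|,\qquad|\mathcal O_n(a_k)-\mathcal O_n(z(kT))|\le2E_k/\Lambda+2|e_k|.$$
Now (2) gives $E_{k+1}\le\frac12E_k+\frac13\Lambda|e_k|$. Iteration completes the proof. ∎

## 6. The rotating Oberbeck–Boussinesq system

Let $\Omega_h\subset\mathbb R^2$ be a bounded $C^2$ domain and $\mathcal D=\Omega_h\times(0,1)$. The system of [12] couples a horizontal velocity $u(x_h,t)$ with a three-dimensional temperature $\theta(x_h,x_3,t)$:
$$
\begin{gathered}
u_t+u\cdot\nabla_hu+\nabla_h\Pi=\mu\Delta_hu-\langle\theta\rangle\nabla_hF,\qquad\operatorname{div}_hu=0,\qquad u|_{\partial\Omega_h}=0,\\
\theta_t+u\cdot\nabla_h(\theta-aF)=\kappa\Delta\theta,\qquad\theta|_{\partial\mathcal D}=\theta_B-\alpha_*\bar\theta .
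\end{gathered}
$$
Here $\langle\theta\rangle$ is the vertical mean, $\bar\theta$ is the mean over $\mathcal D$, $F=\mathbf g\cdot x+|x_h|^2$, $\mu,\kappa>0$ and $0<\alpha_*<1$.

We consider solutions on $[0,T]$ that satisfy
$$\sup_t\big(\|u\|_{H^1}+\|\theta\|_{L^\infty}\big)+\|(u,\theta)\|_{L^2H^2}+\|(u_t,\theta_t)\|_{L^2L^2}\le R.\tag{20}$$
By [12, §3], every strong solution eventually satisfies (20) on all windows of length $T$, with $R$ independent of the initial data. Let $\lambda_1$ be the first Stokes eigenvalue of $\Omega_h$. Let $I_\ell$ be any linear interpolant with $\|I_\ell\phi-\phi\|\le\ell\|\phi\|_{H^1}$.

**Theorem 4.** *Suppose $a\ne0$ and $\theta_B$ is constant on one horizontal plate. For all $T,R>0$ and $\gamma>e^{-\mu\lambda_1T}$ there are $\ell_0,C>0$ with the following property. For $\ell\le\ell_0$, the difference $\delta=(w,\vartheta)$ of any two solutions satisfying (20) obeys*
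$$\|\delta(T)\|\le\gamma\|\delta(0)\|+C\|I_\ell\vartheta\|_{L^2((0,T)\times\mathcal D)}.$$

*Proof.* Let $(u,\theta)$ be the second solution, and put $\Theta=\theta-aF$. Test the difference equations with $w$ and with $\vartheta+\alpha_*\bar\vartheta$, which vanishes on $\partial\mathcal D$:
$$\tfrac12\tfrac d{dt}\|w\|^2+\mu\|\nabla w\|^2=\int(w\cdot\nabla_hw)\cdot u-\int\langle\vartheta\rangle w\cdot\nabla_hF,\tag{21}$$
$$\tfrac12\tfrac d{dt}\big(\|\vartheta\|^2+\alpha_*|\mathcal D|\bar\vartheta^{\,2}\big)+\kappa\|\nabla\vartheta\|^2=\int\Theta\,w\cdot\nabla_h\vartheta.\tag{22}$$
The Ladyzhenskaya and Gronwall inequalities bound $\delta$ in $L^\infty L^2\cap L^2H^1$ by $C\|\delta(0)\|$. Hence
$$\|\vartheta\|_{L^2L^2}\le\|I_\ell\vartheta\|_{L^2L^2}+C\ell\|\delta(0)\|.$$
After decreasing $\gamma$ slightly, it suffices to prove the estimate with $I_\ell$ replaced by the identity.

If that estimate fails, there are normalized differences with $\|\delta_n(0)\|=1$, $\|\delta_n(T)\|\ge\gamma$ and $\vartheta_n\to0$ in $L^2L^2$. By the Aubin–Lions lemma, along a subsequence:

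- $w_n\to w$ strongly in $L^2L^4$ and weakly in $L^2H^1$;
- $u_n\to u$ in $C([0,T];L^4)$;
- $\Theta_n\to\Theta$ weakly in $L^2H^2$ and boundedly almost everywhere.

The limit of the temperature equation is $w\cdot\nabla_h\Theta=0$. Since $w$ is independent of $x_3$, we may take the trace on the isothermal plate. There $\nabla_h\Theta=-2a(x_h-x_*)$, with $x_*=-\mathbf g_h/2$.

So $w$, extended by zero, is divergence free and tangent to the circles centred at $x_*$. In polar coordinates about $x_*$, this means $w=W(r,t)e_\varphi$. Then $w\cdot\nabla_hw=-r^{-1}W^2e_r$. This field is orthogonal to $u$, which has zero flux through every circle.

Integrate (21) with the weight $e^{2\mu\lambda_1t}$. The right side tends to zero, so $\limsup\|w_n(T)\|\le e^{-\mu\lambda_1T}$.

Integrate (22) with the weight $t$. Since $\Theta_nw_n$ converges strongly in $L^2L^2$ and $\nabla\vartheta_n\rightharpoonup0$, we get $\|\vartheta_n(T)\|\to0$. These two limits contradict $\|\delta_n(T)\|\ge\gamma$. ∎

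Thus coarse temperature data determine the long-time behaviour of this system as well.

The argument of Section 5 also applies. Minimize the 4D-Var cost over a compact set of states that contains the true states and whose trajectories satisfy (20). Take $T$ large enough to allow $\gamma=1/4$, and take $\Lambda\ge4C$. Comparison with the true state then gives $E_{k+1}\le\frac34(E_k+\Lambda\|e_k\|)$.

## References

1. L. Agasthya, P. Clark Di Leoni, L. Biferale, *Reconstructing Rayleigh–Bénard flows out of temperature-only measurements using nudging*, Phys. Fluids 34 (2022); arXiv:2201.02306.
2. M. U. Altaf et al., *Downscaling the 2D Bénard convection equations using continuous data assimilation*, Comput. Geosci. 21 (2017); arXiv:1512.04671.
3. S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh A 115 (1990).
4. A. Azouani, E. Olson, E. S. Titi, *Continuous data assimilation using general interpolant observables*, J. Nonlinear Sci. 24 (2014).
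5. J. Charney, M. Halem, R. Jastrow, *Use of incomplete historical data to infer the present state of the atmosphere*, J. Atmos. Sci. 26 (1969).
6. C. R. Doering, P. Constantin, *Variational bounds on energy dissipation in incompressible flows. III. Convection*, Phys. Rev. E 53 (1996).
7. A. Farhat, N. E. Glatt-Holtz, V. R. Martinez, S. A. McQuarrie, J. P. Whitehead, *Data assimilation in large Prandtl Rayleigh–Bénard convection from thermal measurements*, SIAM J. Appl. Dyn. Syst. 19 (2020); arXiv:1903.01508.
8. A. Farhat, M. S. Jolly, E. S. Titi, *Continuous data assimilation for the 2D Bénard convection through velocity measurements alone*, Physica D 303 (2015).
9. A. Farhat, E. Lunasin, E. S. Titi, *Data assimilation algorithm for 3D Bénard convection in porous media employing only temperature measurements*, J. Math. Anal. Appl. 438 (2016); arXiv:1506.08678.
10. A. Farhat, E. Lunasin, E. S. Titi, *On the Charney conjecture of data assimilation employing temperature measurements alone: the paradigm of 3D planetary geostrophic model*, arXiv:1608.04770.
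11. A. Farhat, E. Lunasin, E. S. Titi, *Continuous data assimilation for a 2D Bénard convection system through horizontal velocity measurements alone*, J. Nonlinear Sci. 27 (2017).
12. E. Feireisl, P. Gwiazda, A. Świerczewska-Gwiazda, *On a system of equations arising in meteorology: well-posedness and data assimilation*, arXiv:2602.02328.
13. C. Foias, O. Manley, R. Temam, *Attractors for the Bénard problem: existence and physical bounds on their fractal dimension*, Nonlinear Anal. 11 (1987).
14. F. Fossella, L. Biferale, A. Carrassi, M. Cencini, M. Desbrun, K. Um, *Reconstructing Rayleigh–Bénard flows from temperature-only measurements using the Ensemble Kalman Filter*, arXiv:2611.04795.
15. P. K. Friz, J. C. Robinson, *Parametrising the attractor of the two-dimensional Navier–Stokes equations with a finite number of nodal values*, Physica D 148 (2001).
16. I. Kukavica, J. C. Robinson, *Distinguishing smooth functions by a finite number of point values, and a version of the Takens embedding theorem*, Physica D 196 (2004).
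17. F.-X. Le Dimet, O. Talagrand, *Variational algorithms for analysis and assimilation of meteorological observations: theoretical aspects*, Tellus A 38 (1986).
18. T. Nishida, *A note on a theorem of Nirenberg*, J. Differential Geom. 12 (1977).
19. C. V. Rao, J. B. Rawlings, D. Q. Mayne, *Constrained state estimation for nonlinear discrete-time systems: stability and moving horizon approximations*, IEEE Trans. Automat. Control 48 (2003).
20. C. Seis, *Scaling bounds on dissipation in turbulent flows*, J. Fluid Mech. 777 (2015).
21. R. Temam, *Infinite-Dimensional Dynamical Systems in Mechanics and Physics*, 2nd ed., Springer, 1997.
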